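\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\Est}{\mathsf{Est}}
\newcommand{\td}{\tilde d}
\newcommand{\hd}{\hat d}
\newcommand{\Pm}{\mathbf{P}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}

\begin{document}
\title{Generalized Preconditioning and Shortest Paths\\ in Nearly-Logarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of approximating distances in a weighted undirected graph using little working memory. Connectivity can be decided in $O(\log n)$ space, but for distances the best known bound has been Savitch's $O(\log^2 n)$. We give a deterministic algorithm that finds a $(1+\epsilon)$-approximate shortest path in space
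\[ O\big(\log n\cdot((\log\log n)^2+\log(1/\epsilon))\big). \]
The dependence on $\epsilon$ matches Savitch's bound for directed reachability in $1/\epsilon$ steps, which is a special case. The algorithm follows the plan of Sherman's generalized preconditioning. Solvers for small balls are composed into a crude solver for larger balls, and a crude solver is then used to precondition an accurate one. Here the preconditioner assigns short names to vertices, which compress the recursion stack of Savitch's algorithm to nearly-logarithmic size.

As an application, we construct a generalized preconditioner for undirected uncapacitated minimum-cost flow with the optimal condition number $O(\log n)$, in space $O(\log n(\log\log n)^2)$. It yields an $O(\log n)$-approximate flow in the same space.
\end{abstract}

\section{Introduction}
A basic question in network optimization is how much harder it is to find a nearly optimal route than to find any route at all. For undirected graphs, Sherman's \emph{generalized preconditioning} \cite{Sherman} suggests that it is hardly harder. He showed that a crude linear estimate of routing costs suffices to drive an accurate iterative solver, and obtained an almost-linear time $(1+\epsilon)$-approximation for uncapacitated minimum-cost flow.

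The most prominent uses of this approach, and of the related method of Becker et al.~\cite{BFKL}, concern shortest paths. Approximate shortest paths in undirected graphs can now be found with nearly-linear work and polylogarithmic depth \cite{ASZ,Li,RGHZL}, and in polylogarithmically many passes over a stream \cite{BFKL}. In these models, approximate distances cost only a polylogarithmic factor more than connectivity.

When the resource is \emph{space}, a polylogarithmic factor is the whole question. Undirected connectivity can be decided in $O(\log n)$ bits by Reingold's theorem \cite{Reingold}. Exact distance is NL-complete even in unweighted undirected graphs \cite{Tantau}, and the best bound for it is the $O(\log^2 n)$ of Savitch \cite{Savitch}. Iterative solvers do not directly help, since composing each iteration with the previous one costs another $\log n$ bits, and since building the preconditioner already requires distances. To our knowledge, no algorithm using $o(\log^2 n)$ space was known to approximate undirected distances within any constant factor.

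We show that approximate distances are nearly as easy as connectivity in this model too. For fixed $\epsilon$, a $(1+\epsilon)$-approximate shortest path can be found deterministically in $O(\log n(\log\log n)^2)$ space (Theorem~\ref{main}). From this we obtain an optimal generalized preconditioner for minimum-cost flow in the same space (Theorem~\ref{flow}). We describe the two main tools and the applications in turn.

\subsection{Composing Local Solvers}
In section~\ref{approx} we define \emph{$(\alpha,\beta)$-solvers of size $K$}. Such a solver estimates distances from a vertex within a factor $\alpha$, out to a radius that is within a factor $\beta$ of the radius enclosing $K$ vertices. A solver must use space roughly proportional to $\log K$, so it cannot store even one vertex name. Instead, all solvers share a single pebble and remember short instructions for moving it back.

In section~\ref{comp} we show that two solvers of size about $\sqrt K$ compose into one of size $K$. The first groups the vertices around a sparse set of roots, and the second runs on a graph of roots. Their space requirements add, which is affordable because $2\log\sqrt K=\log K$. However, composition worsens $\alpha$ and $\beta$, and the losses would compound over the recursion.

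\subsection{Preconditioning Savitch's Algorithm}
Section~\ref{precond} shows how to undo the losses. Savitch's algorithm guesses a vertex in the middle of the path and recurses on both halves, so its stack holds $\log n$ names of $\log n$ bits each. For an approximation it is enough to guess a vertex \emph{near} the middle. Given crude distances, we can specify such a vertex relative to the previous guess. This takes about $\log(M/m)$ bits, where $M$ is the size of a ball containing the current subpath and $m$ is the size of the ball in which we are willing to land.

For balls around one fixed vertex, these costs telescope over the scales. But the recursion moves around. It may pay for a long name in a sparse region, and then descend into a dense region where it must pay again. We avoid this by splitting the path at its densest places first. Every name on the stack can then be charged to the balls around the vertex currently being processed. As a result, an $\alpha$-approximation on $N$ points can be improved to a $2$-approximation with only $O(\log N\log\log N)$ more bits, for any constant $\alpha$.

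\subsection{Shortest Paths and Minimum-Cost Flow}
Section~\ref{paths} assembles the shortest path algorithm, and section~\ref{flowsec} constructs the flow preconditioner. The latter is a hierarchical routing scheme like Sherman's, with nested balls in place of lattices.

We note what is not achieved. The space bound is larger than $O(\log n)$, and the resulting time bound is $n^{O((\log\log n)^2)}$ for fixed $\epsilon$. For flows with many sources and sinks we obtain an $O(\log n)$-approximation. Whether a $(1+\epsilon)$-approximate flow can be found in nearly-logarithmic space remains open.

\subsection{Related Work}
Nisan, Szemer\'edi and Wigderson \cite{NSW} were the first to beat Savitch's bound for undirected connectivity, by exploring small neighborhoods and contracting them to landmarks. Their work was improved by Armoni et al.~\cite{ATWZ}, Trifonov \cite{Trifonov} and Reingold \cite{Reingold}. Murtagh, Reingold, Sidford and Vadhan \cite{MRSV} solve undirected Laplacian systems in nearly-logarithmic space. That gives effective resistances, the $\ell_2$ counterpart of the $\ell_1$ problem considered here. Tantau \cite{Tantau} studies approximation in logarithmic space, including shortest path problems.

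Several of our ingredients are borrowed. Landmarks and hashing are used as in \cite{NSW}, and reversible walks with one pebble as in \cite{Koucky,Trifonov}. Our graph of roots is a version of the subemulator of Andoni, Stein and Zhong \cite{ASZ}, which builds on Thorup and Zwick \cite{TZ}. Telescoping sums of ball volumes are familiar from Fakcharoenphol, Rao and Talwar \cite{FRT}. Section~\ref{flowsec} uses their harmonic-sum analysis, together with the routing between consecutive scales of \cite{RGHZL} and a smoothing of approximate distances in the spirit of \cite{RHMGZ}. The new ingredients are the compressed Savitch recursion and its use inside a recursion on ball size.

\section{Approximate Solutions}\label{approx}
The input is read-only, the output is write-only, and we count the bits of work space. The input graph has vertices named $1,\dots,n$ and positive integer lengths bounded by $n^{O(1)}$. We write $d$ for distance and $B(u,r)$ for the closed ball. Logarithms are in base $2$, and are taken to be at least $1$ in asymptotic bounds. Let $\lambda=\log\log n$.

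Our routines share one register holding a vertex name, called the \emph{pebble}. Any routine may read a specified bit of that name.

\begin{defn}
A graph $G$ on $V\subseteq[n]$ is \emph{navigable with $\ell$-bit labels} if it is given by a deterministic routine of the following kind. The routine is called with the pebble at some $v\in V$ and a label $g\in\{0,1\}^\ell$. It either fails, leaving the pebble at $v$, or makes a \emph{move}. A move carries the pebble to some $v'\in V$, and reports a length in $\{1,2,4,\dots\}\cup\{\infty\}$ and a \emph{return label} that moves the pebble from $v'$ to $v$.

Distinct vertices are adjacent if some move between them, in either direction, has finite length. The length of the edge is the least such length.
\end{defn}

A walk of a bounded number of moves is itself a move. Its return label lists the individual return labels in reverse order, and if a step fails then the earlier steps are undone.

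We \emph{rank} the neighbors of each vertex by edge length, breaking ties by name. Let $G|_K$ be the subgraph of edges that have rank at most $K$ at both ends. We always take $K\geq2$.

\begin{lemma}\label{rank}
Let $G$ be navigable with $\ell$-bit labels. With $O(\ell+\log K+\lambda)$ additional bits we can compare the names at the ends of two walks of bounded length, compute degrees, and navigate $G|_K$ with ranks as labels, each move reporting the length of its edge.
\end{lemma}
\begin{proof}
To compare two names, loop over the bit positions. For each position, make each walk, read the bit, and return. We can therefore tell whether two labels lead to the same vertex, and whether a move from the far end of an edge leads back. Edge lengths, degrees and ranks are then found by looping over labels and counting.

To follow rank $i$, find a label leading to the $i$th neighbor and move there. Use the return label to compute the rank of the vertex just left. If it exceeds $K$, go back and fail. Otherwise report that rank and erase everything else.
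\end{proof}

In the same way, any test or count that involves a bounded number of nested loops over $\ell$-bit labels costs $O(\ell+\lambda)$ bits and restores the pebble. We use this fact without further comment.

Define
\[ R_K(u)=\min\{r: |B(u,r)|>K\}, \]
which is $\infty$ if the component of $u$ has at most $K$ vertices. Note that $R_K(u)\geq1$ and $R_K(v)\leq R_K(u)+d(u,v)$.

\begin{defn}
An \emph{$(\alpha,\beta)$-solver of size $K$} for $G$ consists of a navigable graph $G'$ on the same vertices, and a routine that reports a radius $\rho(u)$ for the pebbled vertex $u$. The radius is a power of two or $\infty$. For all $u,v$, with distances taken in $G$:
\begin{enumerate}
\item[(S1)] an edge $uv$ of $G'$ has length at least $d(u,v)$;
\item[(S2)] if $d(u,v)$ is finite and $0<d(u,v)\leq\rho(u)$, then $uv$ is an edge of $G'$ of length at most $\alpha\, d(u,v)$;
\item[(S3)] $R_K(u)\leq\beta\rho(u)$.
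\end{enumerate}
The solver is \emph{standard} if $\alpha=8$, $\beta=512$, $\rho\leq R_K$, and its labels have $\lceil\log K\rceil$ bits.
\end{defn}

Given a solver, a \emph{hop} is an edge of $G$ or $G'$. A shortest path $P$ from $u$ to $v$ can be followed \emph{greedily}, as follows. From the current vertex $x$, take the edge of $G'$ to the last vertex of $P$ within distance $\rho(x)$ of $x$, unless that vertex is $x$. Then, if $v$ has not been reached, take the next edge of $P$. We call this a \emph{stride}. A stride that includes the second step is \emph{full}, and advances by more than $\rho(x)$. Each hop has length at most $\alpha$ times the distance it advances. If every vertex of $P$ before $v$ has radius at least $\rho_0$, there are at most $2d(u,v)/\rho_0+2$ hops.

Every graph $G$ below comes with a power of two $\Delta_G$ that is at least $n$ times its largest edge length. An $(\alpha,\beta)$-solver has no use for edges longer than $\alpha\Delta_G$, and we discard them. The \emph{largest radius} with some property means the largest such power of two $r\leq\Delta_G$. If this is $\Delta_G$ itself, a solver reports its radius as $\infty$. In each use, all sufficiently small constants will have the property. We will always have $\log\Delta_G=O(\lambda\log n)$, so lengths and radii can be stored in $O(\lambda)$ bits.

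\section{Recursive Composition}\label{comp}
Our solvers are built by alternating two operations. The first increases the size and worsens the parameters. The second restores the parameters.

\begin{theorem}[Composition]\label{compose}
There are absolute constants $C_1,C_2$ for which the following holds. Let $G$ be navigable with $\lceil\log K\rceil$-bit labels, and suppose $K'=\lceil C_1\sqrt{K\log K}\rceil$ is less than $K$. A $(C_2,C_2)$-solver of size $K$ for $G$ can be built from a standard solver of size $K'$ for $G$ and a standard solver of size $K'$ for an auxiliary navigable graph $H$.

The graph $H$ depends on a parameter string, its moves call $G$ and the first solver, and $\Delta_H=O(n\Delta_G)$. The parameter string, the labels of $H$, the labels of the new solver, and the additional space all have $O(\log K+\lambda)$ bits.
\end{theorem}

\begin{theorem}[Refinement]\label{refine}
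Fix a constant $C\geq1$, and let $G$ be navigable with $\ell$-bit labels. From a $(C,C)$-solver of size $K$ for $G|_K$ with $O(\log K+\lambda)$-bit labels, we can build a standard solver of size $K$ for $G$, using $O(\ell+\lambda+\log K\log\log K)$ additional bits.
\end{theorem}

We prove Theorem~\ref{compose} in this section and Theorem~\ref{refine} in the next. First we derive their main consequence.

\begin{corollary}\label{crude}
Distances in the input graph can be approximated within a factor $16$ in $O(\log n(\log\log n)^2)$ space.
\end{corollary}
\begin{proof}
Choose a constant $K_0$ such that $K'\leq K^{2/3}$ whenever $K>K_0$. We build a standard solver of size $K$ for a navigable graph $G$ recursively. If $K>K_0$, apply Theorem~\ref{compose} to $G|_K$, obtaining the two smaller solvers by recursion, and then apply Theorem~\ref{refine}.

If $K\leq K_0$, apply Theorem~\ref{refine} to the following solver for $G|_K$. Its moves are the walks of at most $K$ edges, with their lengths rounded up to a power of two. Its radius at $u$ is the largest radius $r$ such that at most $K$ vertices can be reached from $u$ by at most $K$ edges of length at most $r$. For such $r$, the whole component of $u$ among edges of length at most $r$ has at most $K$ vertices. So this is a $(2,2K_0)$-solver.

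The routines are arranged in layers, each calling only those before it: $G|_K$, the first solver, $H$, the second solver, the composed solver, the refinement. At most one call per layer is active at any time, so the space used by the layers adds. The parameter string of $H$ is held by the active call of the composed solver.

Write $b=\log K$. A node of the recursion tree receives a graph with $O(b+\lambda)$-bit labels and uses $O(b\log b+\lambda)$ bits of its own. The constants here do not grow with the depth, since graphs are truncated on entry and standard solvers have short labels. The two children of the node have $b'\leq (b/2)(1+O(\log b/b))$. Since also $b'\leq 2b/3$, the product of the factors $1+O(\log b/b)$ along a branch is bounded. Starting from $K=n$, the nodes at depth $i$ therefore have $b=O(2^{-i}\log n)$. The tree has depth $O(\lambda)$ and $O(\log n)$ nodes, and each level uses $O(\lambda\log n)$ bits. The total is $O(\lambda^2\log n)$. The depth bound also gives $\log\Delta=O(\lambda\log n)$ throughout.

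Finally, round the input lengths up to powers of two. The input graph is navigable, using vertex names as labels. Since $R_n=\infty$, the standard solver of size $n$ has $\rho=\infty$, and its edges give the required estimates.
\end{proof}

Both theorems use the following standard hashing fact.

\begin{lemma}\label{hash}
Let $X$ be a set of integers that are distinct modulo a prime $p$. Consider $q$ triples $(I,Y,m)$ with $I\subseteq Y\subseteq X$ and $1\leq m\leq|I|$. There are functions $h_1,\dots,h_t:\mathbb Z\to\{0,\dots,p-1\}$, with $t=O(\log 2q)$, such that for each triple some set
\[ \{x: h_i(x)<4p/m\} \]
meets $I$ and contains at most $20|Y|/m$ elements of $Y$. The functions are specified by a seed of $O(\log p+t)$ bits, and can be evaluated from the seed and $x\bmod p$ in that much space.
\end{lemma}
\begin{proof}
Let $h(x)=(ax+b)\bmod p$ with $(a,b)$ uniform in $\mathbb Z_p^2$. Its values on $X$ are uniform and pairwise independent. Fix a triple. If $m\leq4$, every $h$ works. Otherwise each element is selected with a probability between $4/m$ and $5/m$, because $p\geq m$. By Chebyshev's inequality, $I$ is missed with probability at most $1/4$. By Markov's inequality, too many elements of $Y$ are selected with probability at most $1/4$.

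The Margulis graph on $\mathbb Z_p^2$ is an $8$-regular expander whose edges are given by fixed affine maps. A random walk with $t$ vertices in it stays inside a given set of density at most $1/2$ with probability $2^{-\Omega(t)}$ \cite{AKS,HLW}. Take the $h_i$ from such a walk and apply a union bound.
\end{proof}

\subsection{Proof of Theorem \ref{compose}}
Let $(G_1,\rho_1)$ be the first solver. Write $\beta=512$ and $R_1=R_{K'}$, so that $\rho_1\leq R_1\leq\beta\rho_1$. Hops are edges of $G$ or $G_1$.

The parameter string consists of a radius $r$ and a description of a set $A$ of vertices. The description is a prime $p\leq(K\log n)^{O(1)}$, a seed from Lemma~\ref{hash} with $t=O(\log K)$, and a subset $T\subseteq[t]$. It specifies
\[ A=\{x: h_i(x)<4p/K'\text{ for some } i\in T\}. \]
Membership of the pebbled vertex in $A$ is tested by reducing its name modulo $p$ one bit at a time.

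\paragraph{The forest.}
Call $x$ \emph{active} if $\rho_1(x)\leq2\beta r$. For active $x\notin A$, consider the walks from $x$ with at most $2\beta+2$ hops and total length at most $8\beta\rho_1(x)$ that end either in $A$ or at a vertex $y$ with $\rho_1(y)\leq\rho_1(x)/2$. The end of the first such walk, in order of labels, is the \emph{parent} of $x$. If there is no such walk, we call $x$ \emph{stranded}. No other vertices have parents.

Along a chain of parents the radius at least halves at each step, except for a final step into $A$. So the parents define a forest. Let $\pi(x)$ be the root of the tree containing $x$. Then
\begin{equation}\label{toroot}
d(x,\pi(x))\leq16\beta\rho_1(x),
\end{equation}
and every tree lies within distance $32\beta^2r$ of its root. The root of a tree that contains an active vertex is either in $A$ or stranded.

If $A$ meets $B(x,R_1(x))$, then $x$ is not stranded. To see this, take a shortest path from $x$ to $A$, which has length at most $\beta\rho_1(x)$. Stop at its first vertex that is in $A$ or has radius at most $\rho_1(x)/2$. Radii are powers of two, so the earlier vertices have radius at least $\rho_1(x)$. Following the path greedily gives a walk of the required kind.

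The forest is navigable. Use the walks of at most $2\beta+2$ hops as moves, with length $1$ if one end is the parent of the other and $\infty$ otherwise. By Lemma~\ref{rank} we may number the forest edges at each vertex.

Consider a vertex with one selected forest edge. A \emph{step} crosses that edge and selects the cyclically next edge at the far end. Steps are invertible. On a tree with $m\geq2$ vertices they form a single cycle of length $2(m-1)$, crossing each edge twice. A \emph{tour} either stays put, or selects an edge and makes at most $2K$ steps, all forward or all backward. A tour is a move: its return label records the final edge, the number of steps, and the opposite direction.

Call a tree \emph{small} if it has at most $K$ vertices. The tours from any vertex of a small tree reach all of it. In any other tree they reach more than $K$ vertices, so smallness can be tested.

\paragraph{The graph of roots.}
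The vertices of $H$ are the roots. A move of $H$ consists of a tour to some vertex $x$, a hop from $x$ to some $x'$, and a tour from $x'$. It fails unless it ends at a root. If $x$ and $x'$ are active and the hop has length $w$, the move has length
\[ 64\beta\max\{\rho_1(x),\rho_1(x'),w\}. \]
Otherwise its length is $\infty$. By (\ref{toroot}), distances in $H$ are at least the corresponding distances in $G$. Let $(H_2,\rho_2)$ be the second solver.

\paragraph{The composed solver.}
Its moves are the edges of $G_1$, together with the following moves for every parameter string, which is included in the label. Starting at $u$, make a tour that ends at a root, then cross an edge of $H_2$ or stay put, and then make a tour to some vertex $v$. The length is
\[ 64\beta\max\{\rho_1(u),\rho_1(v),w\}, \]
where $w$ is the length of the edge of $H_2$, or $1$ if none is used. Property (S1) follows from (\ref{toroot}).

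We say that $A$ \emph{certifies} the radius $r$ at $u$ if either $\rho_1(u)\geq r$, or all of the following hold:
\begin{enumerate}
\item[(a)] the tree of $u$ is small, and $\rho_2(\pi(u))\geq\beta^3r$;
\item[(b)] every tree whose root is joined to $\pi(u)$ by an edge of $H_2$ of length at most $8\beta^3r$ is small;
\item[(c)] every tree joined to a tree in (a) or (b) by a hop of length at most $8r$ is small.
\end{enumerate}
Let $\rho(u)$ be the largest radius certified by some $A$. All of these routines use a bounded number of nested loops over strings of $O(\log K+\lambda)$ bits.

\paragraph{Property (S2).}
Suppose $A$ certifies $r$ at $u$, and let $0<D=d(u,v)\leq r$. If $D\leq\rho_1(u)$, use $G_1$. Otherwise (a)--(c) hold. Every vertex $x$ on a shortest path from $u$ to $v$ has
\[ \rho_1(x)\leq R_1(u)+D\leq2\beta D, \]
and so is active. Follow this path greedily.

Consider a full stride that starts at $x$ and advances by $a>\rho_1(x)$. Its hops have length at most $8a$, and their endpoints have radius at most $R_1(x)+a\leq2\beta a$. So each of these hops corresponds to a move of $H$ of length at most $128\beta^2a$, provided that both of its trees are small. A last stride that is not full corresponds in the same way to length at most $128\beta^2D$. The total is at most $384\beta^2D\leq\beta^3D$.

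We check by induction along the hops that the trees are indeed small. If they are small up to the current vertex, its root is within distance $\beta^3r$ of $\pi(u)$ in $H$. By (a) and (S2) for $H_2$, its tree is among those in (a) and (b). The next hop has length at most $8r$, so the next tree is small by (c).

Therefore $\pi(v)$ is either $\pi(u)$ or joined to it by an edge of $H_2$ of length at most $8\beta^3D$. The composed solver has a move from $u$ to $v$ of length at most $\beta^5D$.

\paragraph{Property (S3).}
Suppose that $X=B(u,4\beta^4r)$ has at most $K$ vertices. We show that some $A$ certifies $r$ at $u$, which gives $R_K(u)\leq8\beta^4\rho(u)$. We may assume $\rho_1(u)<r$. For any $A$, all the trees mentioned in (a)--(c) lie inside $X$, so they are small. It remains to make $\rho_2(\pi(u))$ large.

The product of the differences between names in $X$ has at most $K^2\log n$ prime factors. So the names are distinct modulo some prime $p\leq(K\log n)^{O(1)}$. For each active $x\in B(u,2\beta^4r)$, the ball $B(x,R_1(x))$ lies in $X$ and has more than $K'$ vertices. Apply Lemma~\ref{hash} to the triples $(B(x,R_1(x)),X,K')$, and let $T$ consist of one suitable index for each triple. Then none of these vertices $x$ is stranded, and
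\[ |A\cap X|\leq20tK/K'\leq K' \]
if $C_1$ is large enough.

Every root within distance $\beta^4r$ of $\pi(u)$ in $H$ lies in $B(u,2\beta^4r)$, and its tree contains an active vertex. It is therefore in $A$. So this ball of $H$ has at most $K'$ vertices, and (S3) for $H_2$ gives $\rho_2(\pi(u))\geq\beta^3r$. We may take $C_2=\beta^5$. \qed

\section{Generalized Preconditioning}\label{precond}
We now show how crude distances precondition an accurate computation. The statement concerns an explicitly numbered set of points, and does not involve the pebble.

\begin{theorem}\label{boost}
Let $d$ be a metric on $\{1,\dots,N\}$ and let $\alpha$ be a positive integer. Suppose we have oracles for a function $\td$ with $d\leq\td\leq\alpha d$, and for edge lengths $w(a,b)\in[d(a,b),\infty]$. Given $s\neq s'$ and $0<\epsilon\leq1$, we can compute a number $\hd\geq d(s,s')$ in space
\[ O\big(J\log(\alpha J/\epsilon)\big),\qquad J=\lceil\log(4\alpha N/\epsilon)\rceil. \]
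If some path from $s$ to $s'$ has $w$-length $d(s,s')$, then $\hd\leq(1+\epsilon)d(s,s')$.
\end{theorem}

The algorithm chooses a power of two as its unit of length. It needs oracle values only after they have been rounded up to whole units and capped at $2^{O(J)}$ units. The space for storing the unit and running the oracles is counted separately.

\subsection{Proof of Theorem \ref{boost}}
It suffices to achieve the ratio $1+O(\epsilon)$. Let $L=d(s,s')$. Using $\td(s,s')$, choose the unit so that $N/\epsilon\leq L\leq2\alpha N/\epsilon$.

\paragraph{The algorithm.}
We try every seed from Lemma~\ref{hash}, with a prime $p\in(N,2N]$ and $t=O(J)$, and keep the best result. For a point $x$ and $0\leq j\leq J$, let
\[ Y(x,j)=\{z:\td(x,z)\leq\alpha2^{j+2}\}. \]
A \emph{word} $(j,i,k)$, read relative to $x$, names the $k$th point of $Y(x,j)$ in order of increasing $h_i$, with ties broken by number. Words that name no point are skipped. The \emph{cost} of the word is $\tau+\lceil\log k\rceil$, where $\tau=\lceil\log(2J/\epsilon)\rceil$. A word can be written in a number of bits proportional to its cost.

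The algorithm keeps a stack of words. The first is read relative to $s$, and each later one relative to the point named by its predecessor. The total cost of the stack is limited to a budget $S=O(J\log(\alpha J/\epsilon))$. The recursive procedure $\Est(x,y)$ returns the minimum of
\[ \min_{a,b}\ \lceil\td(x,a)\rceil+\lceil w(a,b)\rceil+\lceil\td(b,y)\rceil \]
and of $\Est(x,z)+\Est(z,y)$ over all words that fit in the remaining budget. Here $z$ is the point named by the word, and the word stays on the stack during both recursive calls. Values are rounded up to floating-point numbers of relative precision $\epsilon/S$. Values above a sufficiently large constant times $2^J$ are replaced by $\infty$. The output is $\Est(s,s')$, which is at least $L$ by the triangle inequality.

A frame of the recursion stores its word, two floating-point numbers, and a flag saying which call is in progress. Since $S=O(J^2)$, each number has $O(\tau)$ bits. The points $x,y,z$ are \emph{not} stored in the frame. When they are needed, we scan the stack from the bottom, keeping only the last point named and the two current endpoints. Each word is decoded by counting, with calls to $\td$. This takes $O(J)$ bits, which are reused. The total space is $O(S)$.

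It remains to exhibit a good recursion tree within the budget. Let $P$ be a simple path from $s$ to $s'$ of $w$-length $L$, and put $\delta=\epsilon/(\alpha J^2)$. Fix a seed that satisfies Lemma~\ref{hash} for all triples
\[ \big(B(v,\delta2^j),\ Y(x,j'),\ |B(v,\delta2^j)|\big),\qquad 0\leq j,j'\leq J, \]
in which the first set is contained in the second. There are at most $N^2(J+1)^2$ of them.

\paragraph{Splitting the path.}
We repeatedly split $P$ at interior vertices until every piece is a single edge. Let $|Q|$ be the length of a piece $Q$, with edge lengths rounded up to integers. Then $|P|\leq L+N\leq2^J$. The \emph{scale} of $Q$ is the integer $j$ with $2^{j-1}<|Q|\leq2^j$. At most one child of a piece has the same scale as the piece. The pieces of each scale therefore form chains, which we call \emph{runs}.

Consider a run of scale $j$ with first piece $Q_0$. Let $Q^+$ be the parent of $Q_0$, or $P$ itself if $Q_0=P$. Let $j'$ be the scale of $Q^+$, and let $M$ be the size of the ball of radius $\alpha2^{j'+3}$ around the first vertex of $Q^+$. For an interior vertex $v$ of $Q_0$, define
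\[ c(v)=\tau+6+\log\frac{M}{|B(v,\delta2^j)|}, \]
and call $\lceil\log c(v)\rceil$ its \emph{class} in this run. There are $O(J)$ classes.

We split each piece of the run at an interior vertex of least class. Among those, we choose one closest along the path to the midpoint of $Q_0$.

Each class is used at most twice in a run. Indeed, every piece of the run is longer than $|Q_0|/2$, so it has that midpoint in its interior. After a split on one side of the midpoint, no vertex of the same class remains in the interior on that side. A split at the midpoint ends the run.

\paragraph{Naming the splits.}
For each split vertex $v$, we choose a representative $z_v\in B(v,\delta2^j)$, where $j$ is the scale of the piece being split. We proceed from the top of the tree. Let $x$ be the representative of the previous split, or $s$ if there is none. Then $x$ is within distance $\delta2^{j'}$ of $Q^+$, so
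\[ B(v,\delta2^j)\subseteq Y(x,j')\qquad\text{and}\qquad |Y(x,j')|\leq M. \]
By the choice of seed, some point of $B(v,\delta2^j)$ has rank at most $20M/|B(v,\delta2^j)|$ in $Y(x,j')$ under some $h_i$. Let $z_v$ be that point. It is named relative to $x$ by a word of cost at most $c(v)$. The endpoints $s,s'$ represent themselves.

\paragraph{The budget.}
Fix a branch of the tree, and let $u$ be the last split vertex on it. Then $u$ is interior to every piece that is split along the branch. In each run met by the branch, the split vertices on the branch therefore have class at most that of $u$. Each class occurs at most twice, so their words have total cost at most $8c(u)$.

Let the runs on the branch have scales $j_1>j_2>\cdots$, and put $j_0=j_1$. Write $f(i)=\log|B(u,2^i)|$, a nondecreasing function with values in $[0,\log N]$. Put $a=\lceil\log\alpha\rceil+4$ and $b=\lceil\log(1/\delta)\rceil$. In the $k$th run,
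\[ c(u)\leq\tau+6+f(j_{k-1}+a)-f(j_k-b). \]
An increment $f(i+1)-f(i)$ contributes to the right side only if $j_k-b\leq i<j_{k-1}+a$. This holds for at most $a+b+2$ values of $k$. The whole branch therefore costs at most
\[ 8(J+1)(\tau+6)+8(a+b+2)\log N=O\big(J\log(\alpha J/\epsilon)\big). \]
We take this bound as $S$.

\paragraph{The value.}
At the leaf for an edge $ab$ of $P$, the procedure is called on $(z_a,z_b)$ and may use that edge. Summing over the leaves gives at most
\[ L+3N+2\alpha\sum_v d(v,z_v). \]
A run of scale $j$ has $O(J)$ splits, each with $d(v,z_v)\leq\delta2^j\leq2\delta|Q_0|$. The first pieces of different runs of the same scale are edge-disjoint, and there are at most $J+1$ scales. The last term is therefore $O(\alpha\delta J^2L)=O(\epsilon L)$. Also $N\leq\epsilon L$. The recursion has depth at most $S$, so rounding contributes a further factor $1+O(\epsilon)$. \qed

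\subsection{Proof of Theorem \ref{refine}}
Write $\bar G=G|_K$, and let $(G_0,\rho_0)$ be the given solver. We may take $C$ to be an integer. We restore first the accuracy and then the radius.

\paragraph{Restoring the accuracy.}
In this step, distances and $R_K$ refer to $\bar G$. For a vertex $u$ and a radius $r$, let $U$ consist of $u$ and its neighbors in $G_0$ along edges of length at most $Cr$. Call $r$ \emph{safe} at $u$ if $|U|\leq K$ and $\rho_0(x)\geq2Cr$ for all $x\in U$.

Since $U\subseteq B(u,Cr)$, the radius $r$ is safe whenever $R_K(u)>3C^2r$. Let $\rho_a(u)$ be the largest safe radius. Then $R_K\leq C'\rho_a$, where $C'=6C^2$.

If $r$ is safe, then $B(u,r)\subseteq U$. Moreover, any two points of $U$ are within distance $2Cr$, so the edges of $G_0$ approximate all distances in $U$ within a factor $C$. Number the points of $U$ by rank. The length of an edge of $G_0$ or $\bar G$ between two numbered points can be found by moving to one of them, looping over its labels, and comparing names.

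Apply Theorem~\ref{boost} to $U$, with $\td$ given by $G_0$, with $w$ given by $\bar G$, and with $\epsilon=1$. This uses $O(\log K\log\log K+\lambda)$ bits. For every $v\in U$ we obtain an upper bound on $d(u,v)$. If $v\in B(u,r)$, a shortest path to $v$ lies in $U$, so the bound is at most $2d(u,v)$.

Let $G_a$ have the same moves as $G_0$. A move from $u$ to another point of $U$, taken at the largest safe radius, has this bound as its length, rounded up to a power of two. All other moves have length $\infty$. Then $(G_a,\rho_a)$ is a $(4,C')$-solver of size $K$ for $\bar G$.

\paragraph{Restoring the radius.}
Distances and $R_K$ now refer to $G$. The moves of $G_b$ are the walks of at most $2C'+2$ edges of $\bar G$ or $G_a$, with total length rounded up to a power of two. Let $X$ consist of $u$ and its neighbors in $G_b$ along edges of length at most $8r$. Call $r$ \emph{complete} at $u$ if:
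\begin{enumerate}
\item[(a)] $|X|\leq K$;
\item[(b)] $\rho_a(x)\geq r/C'$ for every $x\in X$;
\item[(c)] every edge of $G$ of length at most $r$ that has an end in $X$ belongs to $\bar G$.
\end{enumerate}

If $r$ is complete, every $v\neq u$ in $B(u,r)$ is joined to $u$ in $G_b$ by an edge of length at most $8d(u,v)$. We prove this by induction on $d(u,v)$. The earlier vertices on a shortest path to $v$ are in $X$. By (c) the path lies in $\bar G$, and by (b) it can be followed greedily in at most $2C'+2$ hops. Their total length is at most $4d(u,v)$. In particular, $|B(u,r)|\leq K$.

If $r$ is not complete, then $R_K(u)\leq10r$. If (a) fails, this is because $X\subseteq B(u,8r)$. If (b) fails at $x$, then $R_K(x)<r$, since balls in $G$ contain the corresponding balls in $\bar G$. If (c) fails, the missing edge has rank above $K$ at one of its ends. That end is within distance $9r$ of $u$ and has $R_K\leq r$.

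Let $r^*$ be the largest complete radius. The new solver is $G_b|_K$ with $\rho(u)=r^*/16$. If $r^*=\Delta_G$, the component of $u$ has at most $K$ vertices, no edge of $G_b$ in it is removed, and we report $\infty$. Otherwise
\[ \rho(u)\leq R_K(u)\leq20r^*\leq512\rho(u). \]
Suppose $0<d(u,v)\leq\rho(u)$. Every neighbor of $u$ or $v$ in $G_b$ that is ranked no later than the edge $uv$ lies in $B(u,9\rho(u))$, which has at most $K$ vertices. So the edge survives in $G_b|_K$. By Lemma~\ref{rank}, ranks serve as labels, and the solver is standard. \qed

\section{Shortest Paths}\label{paths}
\begin{theorem}\label{main}
There is a deterministic algorithm that takes an $n$-vertex undirected graph with positive integer lengths bounded by $n^{O(1)}$, two vertices $s,s'$, and $0<\epsilon\leq1$. It outputs a path from $s$ to $s'$ of length at most $(1+\epsilon)d(s,s')$, or reports that there is no path, in space
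\[ O\big(\log n\cdot((\log\log n)^2+\log(1/\epsilon))\big). \]
\end{theorem}
\begin{proof}
Corollary~\ref{crude} identifies the component of $s$ and gives an oracle $\td$ on it with $\alpha=16$. If $\epsilon\geq1/n$, Theorem~\ref{boost} gives a $(1+\epsilon)$-approximation to any distance in this component, using $O(\log n(\lambda+\log(1/\epsilon)))$ more bits. If $\epsilon<1/n$, Savitch's algorithm computes exact distances within the stated bound.

To produce a path, let $\hd$ be such an approximation with error $\epsilon'=c\epsilon/\log n$ for a small constant $c$, and with $\hd(x,x)=0$. For a pair $x\neq y$, choose the first edge $ab$, of length $w(a,b)$, such that
\begin{gather*}
\hd(x,a),\ \hd(b,y)\leq0.6\,\hd(x,y),\\
\hd(x,a)+w(a,b)+\hd(b,y)\leq(1+\epsilon')\hd(x,y).
\end{gather*}
The edge containing the midpoint of a shortest path qualifies. Recurse on $(x,a)$ and $(b,y)$.

The recursion has depth $O(\log n)$, so it defines a walk of length at most $(1+\epsilon')^{O(\log n)}d(s,s')\leq(1+\epsilon)d(s,s')$. A node of this recursion is specified by $O(\log n)$ left-right choices, and its pair can be recomputed from the top. We can therefore list the edges of the walk in order with $O(\log n)$ more bits. To obtain a simple path, leave each vertex along the edge that follows its last occurrence in the walk.
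\end{proof}

The term $\log n\log(1/\epsilon)$ cannot be improved without improving Savitch's algorithm. Take a directed graph with layers $0,\dots,k$ and forget the directions. A vertex of the first layer and a vertex of the last are at distance $k$ if a directed path joins them, and at distance at least $k+2$ otherwise. So the case $\epsilon=1/k$ decides directed reachability in $k$ steps, for which Savitch's bound is $O(\log n\log k)$.

\section{Preconditioning Min-Cost Flow}\label{flowsec}
Let the input graph be connected. For demands $b$ on the vertices with total zero, let $\|b\|_\opt$ be the least cost of a flow that routes $b$. A flow pays the length of an edge for each unit sent across it. In Sherman's framework, a preconditioner for this problem is a matrix $\Pm$ for which $\|\Pm b\|_1$ approximates $\|b\|_\opt$, and the approximation factor is the generalized condition number.

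\begin{theorem}\label{flow}
In $O(\log n(\log\log n)^2)$ space we can deterministically output a matrix $\Pm$ with $n^{O(1)}$ rows such that, for all demands $b$,
\[ \tfrac13\|b\|_\opt\leq\|\Pm b\|_1\leq O(\log n)\,\|b\|_\opt. \]
Given integer demands bounded by $n^{O(1)}$, we can output a flow routing them at cost $O(\log n)\|b\|_\opt$ in the same space.
\end{theorem}

No linear map into $\ell_1$ achieves a factor $o(\log n)$, even on the hypercube \cite{KN} or the planar grid \cite{GO}.

Approximate distances may change abruptly between adjacent vertices, so we need to smooth them first.

\begin{lemma}\label{smooth}
In $O(\log n(\log\log n)^2)$ space we can compute integers $f_s(v)$ such that, for all vertices $s,u,v$,
\[ d(s,v)\leq f_s(v)\leq2d(s,v)\qquad\text{and}\qquad|f_s(u)-f_s(v)|\leq5d(u,v). \]
\end{lemma}

Assuming the lemma, we prove the theorem. Let $D=n^{O(1)}$ bound the diameter, and let $T=\lceil\log2D\rceil$. For an integer $r\geq1$, put $S_r(v)=\{s:f_s(v)\leq r\}$, and let $\nu_r(v)$ be the uniform distribution on this set. For $0\leq j\leq T$, let $p_j(v)$ be the average of $\nu_r(v)$ over $2^j\leq r<2^{j+1}$. Let $p_{-1}(v)$ be the point mass at $v$. The rows of $\Pm$ are indexed by triples $(j,s,s')$ with $0\leq j\leq T$, and
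\[ \Pm_{(j,s,s'),v}=2^j\,p_{j-1}(v)(s)\,p_j(v)(s'). \]

Consider sending $2^{-j}(\Pm b)_{j,s,s'}$ units from $s$ to $s'$ for every row. The net supply that this routes is
\[ \sum_vb(v)\sum_{j=0}^T\big(p_{j-1}(v)-p_j(v)\big)=b, \]
because $p_T(v)$ does not depend on $v$ and $b$ sums to zero. A nonzero row has $d(s,s')\leq3\cdot2^j$. Using shortest paths therefore shows that $\|b\|_\opt\leq3\|\Pm b\|_1$. Using the paths of Theorem~\ref{main} with $\epsilon=1$ gives a flow of cost at most $6\|\Pm b\|_1$, whose value on each edge is a sum that we can compute.

Every flow is a sum of flows on single edges. For the upper bound it therefore suffices to consider one unit of demand between distinct vertices $u$ and $v$. The distance between two product distributions is at most the sum of the distances between their factors, so
\[ \|\Pm b\|_1\leq2+3\sum_{r\geq1}\|\nu_r(u)-\nu_r(v)\|_1\leq2+6\sum_{r\geq1}\frac{|S_r(u)\,\triangle\,S_r(v)|}{|S_r(u)\cup S_r(v)|}. \]
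Order the vertices $s$ by $\min\{f_s(u),f_s(v)\}$. The $i$th vertex lies in the symmetric difference for at most $5d(u,v)$ values of $r$, and for each of them the union has at least $i$ elements. The last sum is at most $5d(u,v)\sum_{i\leq n}1/i=O(\log n)\,d(u,v)$, as required.

To keep the arithmetic exact, round the probabilities in each $\nu_r(v)$ down to multiples of $2^{-\lceil\log nD\rceil}$, and place the remainder on the first vertex of $S_r(v)$. The routing argument is unchanged, and the last bound grows by $O(1)$. All numbers now have $O(\log n)$ bits. \qed

\subsection{Proof of Lemma \ref{smooth}}
Let $k=\lceil\log D\rceil+1$ and $\epsilon=1/(8k)$. Let $\hd$ be the $(1+\epsilon)$-approximate distances given by the lengths of the paths in Theorem~\ref{main}. Fix $s$, put $\mu_i=1+i/k$, and define
\[ g_0(v)=\hd(s,v),\qquad g_i(v)=\min_u\ \big(g_{i-1}(u)+\mu_i\hd(u,v)\big)\quad(1\leq i\leq k). \]
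Clearly $d(s,v)\leq g_i(v)\leq\hd(s,v)$. We claim that for all $v,v'$,
\[ g_i(v')-g_i(v)\leq\mu_i(1+\epsilon)\,d(v,v')+2^{-i}D. \]
For $i=0$ this follows from the triangle inequality. For $i\geq1$, let $u$ attain the minimum for $v$. Then
\[ \mu_id(u,v)\leq g_{i-1}(v)-g_{i-1}(u)\leq\mu_{i-1}(1+\epsilon)\,d(u,v)+2^{1-i}D. \]
Since $\mu_i-\mu_{i-1}(1+\epsilon)\geq1/(2k)$, we get $d(u,v)\leq4k2^{-i}D$. Using the same $u$ for $v'$,
\[ g_i(v')\leq g_i(v)+\mu_i\epsilon\,d(u,v)+\mu_i(1+\epsilon)\,d(v,v'), \]
and the middle term is at most $2^{-i}D$. This proves the claim. Distances are integers, so $f_s=\lceil g_k\rceil$ satisfies both inequalities of the lemma.

Finally, $g_k(v)$ is the least cost of a chain of $k+1$ steps from $s$ to $v$, where step $i$ costs $\mu_i$ times its $\hd$-length. We compute it by trying every middle vertex of the chain and recursing on both halves. This recursion has depth $O(\log k)=O(\lambda)$ and uses $O(\log n)$ bits per level. The calls to $\hd$ use $O(\lambda^2\log n)$ bits. \qed

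\end{document}
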